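\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{plain}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem*{thD}{Theorem D}
\newtheorem*{thE}{Theorem E}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Khat}{\hat{K}_\infty}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
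\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\bt}{\widetilde{\mathbf{B}}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Tay}{\mathrm{Tay}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\dan}{\text{-}\mathrm{an}}
\newcommand{\dla}{\text{-}\mathrm{la}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Locally analytic vectors and differentially closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11S; 12H05; 12H25; 03C60; 22E}
\keywords{locally analytic vector; $p$-adic period; Sen theory; differentially closed field; $p$-adic monodromy}

\begin{document}

\begin{abstract}
Let $\sigma \neq 1$ be a continuous automorphism of $\mathbf{C}_p$ such that $\sigma^{p^n} \to 1$. The elements $z$ of $\mathbf{C}_p$ for which $t \mapsto \sigma^t(z)$ is locally analytic form a field, on which $\log \sigma$ is a derivation. We prove that this field is differentially closed, and even saturated. Galois theory thus provides a canonical example of a differentially closed field.

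More generally, we show that every consistent system of algebraic partial differential equations over the field of locally analytic vectors of a $p$-adic Lie extension has a solution in a finite extension of that field. We also prove a nonlinear monodromy theorem for the Cauchy-Riemann operators on Berger's rings of locally analytic periods, an analogous result for noncommuting derivations, and an Ax-Kochen-Ershov principle.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $K_\infty/K$ be a Galois extension whose group $\Gamma$ is a $p$-adic Lie group. Berger \cite{Be16} and Berger and Colmez \cite{BC16} proposed to study such an extension through the locally analytic vectors for $\Gamma$ in $\Khat$ and in Fontaine's rings of periods. The Lie algebra of $\Gamma$ acts on these vectors by derivations, so that descent problems become differential equations. For example, Berger's proof that $F$-analytic representations are overconvergent rests on a monodromy theorem (theorem 6.1 of \cite{Be16}), which solves a \emph{linear} system of $p$-adic Cauchy-Riemann equations. Both articles raise the problem of describing the rings that occur. In this article, we ask which differential equations can be solved in them. For $\Khat^{\la}$, the answer is that after a finite extension, all consistent equations can.

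Recall that a field of characteristic $0$ with $m$ commuting derivations is \emph{differentially closed} if every finite system of differential polynomial equations and inequations that has a solution in some differential extension field already has a solution in the field. These fields, introduced by Robinson \cite{Ro59}, play in differential algebra the role that algebraically closed fields play in algebra. They are usually obtained by adjoining solutions one at a time, and the lack of a natural example, which would be to them what $\mathbf{C}$ is to algebraically closed fields, has often been pointed out (see the introductions of \cite{Sp21} and \cite{Ha26}).

Let $\sigma \neq 1$ be an element of $G_{\Qp}=\Gal(\Qpbar/\Qp)$ such that $\sigma^{p^n} \to 1$, for instance a nontrivial element of the wild inertia group. Let $\Cp^{\sigma\dla}$ be the set of $z \in \Cp$ such that $t \mapsto \sigma^t(z)$ is a locally analytic function on $\Zp$. It is endowed with the derivation
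\[ (\log \sigma)(z) = \lim_{n \to +\infty} \frac{\sigma^{p^n}(z)-z}{p^n}. \]
Let $\cont = 2^{\aleph_0}$. Our first result is the following (theorem \ref{onesigma}).

\begin{thA}
The field $\Cp^{\sigma\dla}$, with the derivation $\log \sigma$, is differentially closed. It is the saturated differentially closed field of cardinality $\cont$.
\end{thA}

Saturated means here that if $\cF$ is a differential subfield of cardinality $<\cont$, then every finitely generated differential field extension of $\cF$ embeds in $\Cp^{\sigma\dla}$ over $\cF$. Hence $\Cp^{\sigma\dla}$ is a universal differential field in the sense of Kolchin \cite{Ko73}. As an abstract differential field, it depends neither on $\sigma$ nor on $p$. Every derivation of a field of characteristic $0$ and cardinality $\leq \cont$ becomes, after embedding the field in $\Cp$, the restriction of $\log \sigma$.

Now let $K$ be any complete valued extension of $\Qp$ and let $K_\infty/K$ be any $p$-adic Lie extension, of dimension $d$. The $\Khat^{\la}$-vector space of derivations of $\Khat^{\la}$ spanned by $\Lie(\Gamma)$ has a basis $\partial_1,\hdots,\partial_m$ of commuting partial derivatives (proposition \ref{liecoord}). If $K/\Qp$ is finite and $K_\infty/K$ is infinitely ramified, then $m=d-1$. The following is theorem \ref{lieclosed}.

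\begin{thB}
The field $\Kbar \cdot \Khat^{\la}$ is an algebraic closure of $\Khat^{\la}$, and it is differentially closed for $\partial_1,\hdots,\partial_m$. If $K$ has cardinality $\cont$, then it is saturated, so that its isomorphism class as a differential field depends only on $m$.
\end{thB}

Theorem B is a monodromy theorem: equations acquire solutions after replacing $K$ with a finite extension. The equations may be nonlinear and overdetermined, and no Frobenius structure is needed.

Our method also applies to the rings of periods of \cite{Be16}. Let $K_\infty/K$ be a Lubin-Tate extension attached to a field $F \neq \Qp$, and let $\cL = (E \otimes_F \bt^I_K)^{\la}$, with its Cauchy-Riemann operators $\{\partial_\tau\}_{\tau \neq \Id}$. A system of equations with coefficients in a differential subalgebra $\cA$ of $\cL$ is encoded by a differential $\cA$-algebra $S$. The $\cA$-algebra maps $S \to \cL$ are its \emph{formal solutions}, and those that commute with the $\partial_\tau$ are its \emph{solutions}. The following is a special case of theorem \ref{mono}.

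\begin{thC}
If $S$ is of finite type over $\cA$, then every formal solution is a limit of solutions. If $S$ is a domain that contains $\cA$ and is finitely generated as a differential $\cA$-algebra, then there exists $h \neq 0$ in $S$ such that every formal solution that sends $h$ to a unit is a limit of solutions.
\end{thC}

The Lie algebra of $\Gamma$ is finite dimensional, whereas the logarithms of several independent automorphisms of $\Cp$ turn out to satisfy no relation at all. We define $\Cp^{\sigma\dla}$ for a tuple $\sigma=(\sigma_1,\hdots,\sigma_r)$ in section \ref{autsec}, and prove the following (theorem \ref{free}).

\begin{thD}
If $\sigma_1,\hdots,\sigma_r$ is a basis of a closed free pro-$p$ subgroup of $G_{\Qp}$, then $\Cp^{\sigma\dla}$, with the derivations $\log \sigma_1,\hdots,\log \sigma_r$, is existentially closed among fields with $r$ derivations that are not required to commute.
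\end{thD}

The wild inertia group is a free pro-$p$ group \cite{Iw55}, so theorem D applies to any minimal set of generators of any of its finitely generated closed subgroups. It gives a natural model of the theory of fields with generic free derivations of Moosa and Scanlon \cite{MS14}. Finally, our fields come with a valuation, which we can take into account (theorem \ref{ake}).

\begin{thE}
The first order theory of the valued differential field $\Khat^{\la}$ depends only on $m$ and on the theory of the valued field $K_\infty$. The theory of the valued differential field $\Cp^{\sigma\dla}$ of theorem A does not depend on $\sigma$, eliminates quantifiers, and is decidable.
\end{thE}

Let us compare these results with earlier work. Seidenberg \cite{Se58} embedded finitely generated differential fields in fields of complex meromorphic functions. Differentially closed fields have been constructed from Nash functions by Spodzieja \cite{Sp21}, and from iterated power series by Le\'on S\'anchez and Tressl \cite{LT24}. The closest work is that of Hanson \cite{Ha26}. The germs of meromorphic functions at a complex number do not form a differentially closed field, and he obtains a natural family of such fields (a ``haystack'') by replacing the complex number with an idealized generic point. In theorem A, a single field is cut out of $\Cp$ by a regularity condition, and the derivation is given by the Galois action. In this respect, theorem A resembles Hrushovski's theorem \cite{Hr04} that a limit of Frobenius maps is a generic automorphism.

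Our proofs use several known ideas. The main one is Berger's observation (\S\S 5-6 of \cite{Be16}, see also \cite{BC16}) that a coordinate can be made arbitrarily small by subtracting a constant from it, so that it can be substituted in any series with a positive radius of convergence. We apply this to the twisted Taylor morphism of \cite{LT24}. Convergence is obtained by an ultrametric version of Riquier's method of weights \cite{Ri10}, along with a form of Tressl's structure theorem \cite{Tr02}. Theorem D relies instead on Tate's almost \'etale descent \cite{Ta67}. Theorem E is deduced from the general theory of generic derivations of Fornasiero and Terzo \cite{FT23} (for one derivation, see also \cite{GP10} and \cite{Ng23}); what we add is that locally analytic vectors satisfy its axioms.

We should also say what is not proved here. Theorem C concerns one closed interval $I$ at a time. We do not glue solutions as $I$ varies, so we do not answer question 9.3 of \cite{Be16}, which is about the whole ring of pro-analytic vectors. Nor do we obtain any application to the $p$-adic local Langlands correspondence.

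\subsection*{Structure of the article}
Section 1 isolates the properties of locally analytic vectors that we use. In section 2, we turn formal solutions of moderate growth into solutions, and in section 3 we show that there are enough of them. Theorems B and C are proved in section 4. Section 5 is about automorphisms of $\Cp$ and contains the proofs of theorems A and D. Theorem E is proved in section 6.

\section{Locally analytic vectors and small coordinates}
\label{lasec}

All rings are commutative $\QQ$-algebras. All norms on algebras are ultrametric and submultiplicative, with $\|1\|=1$. Except in section \ref{autsec}, a differential ring is a ring with $m$ commuting derivations $\partial_1,\hdots,\partial_m$. We use multi-index notation for $\alpha \in \NN^m$, and $e_1,\hdots,e_m$ is the standard basis of $\NN^m$. The norm of a tuple is the maximum of the norms of its entries.

\begin{defi}
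Let $\cL$ be a $\Qp$-algebra with a norm $|\cdot|$. An \emph{exhaustion} of $\cL$ is a family of subalgebras $\cL_n$, increasing along a directed set of indices and with union $\cL$, such that
\begin{enumerate}
\item each $\cL_n$ is a Banach $\Qp$-algebra for a norm $\|\cdot\|_n$;
\item if $w \in \cL_n$, then $\|w\|_{n'} \leq \|w\|_n$ for $n' \geq n$, and $\|w\|_{n'} = |w|$ for $n' \gg 0$.
\end{enumerate}
A derivation of $\cL$ is \emph{continuous} if it restricts to a continuous endomorphism of $\cL_n$ for all $n \gg 0$.
\end{defi}

A continuous derivation is usually not continuous for $|\cdot|$. If $\rho>0$, let $\cL_n\langle X \rangle_\rho$ be the Banach algebra of series $\sum w_\alpha X^\alpha$ with $w_\alpha \in \cL_n$ and $\|w_\alpha\|_n \rho^{|\alpha|} \to 0$, and let $\cL\langle X \rangle_\rho = \cup_n \cL_n\langle X \rangle_\rho$. If $\xi$ is a tuple of elements of $\cL$ with $|\xi| \leq \rho$, then $\|\xi\|_n \leq \rho$ for $n \gg 0$. We therefore have an evaluation map $f \mapsto f(\xi)$ from $\cL\langle X \rangle_\rho$ to $\cL$. If $\partial$ is a continuous derivation, which we let act on series through their coefficients, then
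\begin{equation}\label{chain}
\partial(f(\xi)) = (\partial f)(\xi) + \sum_j \partial(\xi_j) \cdot \frac{\partial f}{\partial X_j}(\xi).
\end{equation}

\begin{lemm}\label{algclosed}
If $\cL$ is a dense subring of a complete valued field $\hat{\cL}$, and if $\cL$ has an exhaustion for the induced norm, then $\cL$ is a field that is algebraically closed in $\hat{\cL}$.
\end{lemm}

\begin{proof}
If $w \in \cL$ is nonzero, there exists $u \in \cL$ with $|1-uw|<1$. We have $\|1-uw\|_n<1$ for $n \gg 0$, so that $w$ is invertible in $\cL_n$.

Let $z \in \hat{\cL}$ be a simple root of $P \in \cL[Z]$. For $z_0 \in \cL$ close to $z$ and $\ell \geq 0$, write
\[ \frac{P(z_0+p^\ell Y)}{p^\ell P'(z_0)} = b_0 + Y + b_2 Y^2 + b_3 Y^3 + \cdots. \]
By taking $\ell$ large and then $z_0$ close enough to $z$, we can assume that $|b_j|<1$ for all $j \neq 1$ and that $|z-z_0| \leq |p|^\ell$. The map $Y \mapsto -b_0-\sum_{j \geq 2} b_j Y^j$ is a contraction of the unit ball of $\hat{\cL}$, with fixed point $(z-z_0)/p^\ell$. It is also a contraction of the unit ball of $\cL_n$ for $n \gg 0$, so that $z \in \cL_n$.
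\end{proof}

\begin{defi}
Let $\cL$ be endowed with an exhaustion and with commuting continuous derivations $\partial_1,\hdots,\partial_m$. A \emph{system of coordinates} is a tuple $\xi \in \cL^m$ such that $\partial_i(\xi_j)$ is $1$ if $i=j$ and $0$ otherwise. We say that $\cL$ \emph{has small coordinates} if there are systems of coordinates with $|\xi|$ arbitrarily small.
\end{defi}

Our examples come from the following facts (lemmas 2.4, 2.5 and 2.6 of \cite{BC16}). Let $\Gamma$ be a compact $p$-adic Lie group that acts continuously, by isometric ring automorphisms, on a Banach $\Qp$-algebra $W$. Let $\Gamma_n = \Gamma_0^{p^n}$, where $\Gamma_0$ is a uniform open subgroup of $\Gamma$. Let $W^{\Gamma_n\dan}$ be the space of $w \in W$ whose orbit map is analytic on $\Gamma_n$, endowed with the Gauss norm of the orbit map. These spaces form an exhaustion of $W^{\la}$, on which $\Lie(\Gamma)$ acts by continuous derivations.

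Let $K$ be a complete valued extension of $\Qp$, and let $K_\infty/K$ be a Galois extension whose group $\Gamma$ is a $p$-adic Lie group. By lemma \ref{algclosed}, $\Khat^{\la}$ is a field. Let $\cD$ be the $\Khat^{\la}$-vector space of derivations of $\Khat^{\la}$ spanned by $\Lie(\Gamma)$, and let $m = \dim \cD$. The linear forms $D \mapsto D(x)$, for $x \in \Khat^{\la}$, have no common zero on $\cD \setminus \{0\}$, so that they span the dual of $\cD$. Choose any $x_1,\hdots,x_m$ that give a basis of the dual, and let $\partial_1,\hdots,\partial_m \in \cD$ be the dual basis. Let $\cU = \Kbar \cdot \Khat^{\la}$, seen inside the completion of $\Kbar$.

\begin{prop}\label{liecoord}
The derivations $\partial_i$ commute, and both $\Khat^{\la}$ and $\cU$ have small coordinates. The field $\cU$ is an algebraic closure of $\Khat^{\la}$.
\end{prop}

\begin{proof}
The space $\cD$ is stable under brackets, and $[\partial_i,\partial_j]$ kills $x_1,\hdots,x_m$, so that it is zero. The elements of $K_\infty$ are killed by $\Lie(\Gamma)$. Hence $x-a$ is a system of coordinates for every $a \in K_\infty^m$, and $|x-a|$ can be made arbitrarily small.

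The open subgroups $H$ of $\Gal(\Kbar/K)$ whose image in $\Gamma$ is one of the $\Gamma_n$ form a basis of neighborhoods of $1$. Given such an $H$, let $L=\Kbar^H$, $L_\infty = L K_\infty$ and $K_n = K_\infty^{\Gamma_n}$. We have $\Gal(L_\infty/L)=\Gamma_n$ and $\hat{L}_\infty = L \otimes_{K_n} \Khat$, so that
\[ \hat{L}_\infty^{\Gamma_n\dan} = L \otimes_{K_n} \Khat^{\Gamma_n\dan}. \]
These algebras form an exhaustion of $\cU$, to which the $\partial_i$ extend as continuous $\Kbar$-linear derivations. The ring $\cU$ is algebraic over $\Khat^{\la}$. It is dense in the completion of $\Kbar$, so that it is an algebraically closed field by lemma \ref{algclosed}.
\end{proof}

\begin{rema}\label{valuem}
The value of $m$ plays no role in our proofs. Here are two examples.
\begin{enumerate}
\item Assume that $K/\Qp$ is finite and that $K_\infty/K$ is infinitely ramified. By theorem 1.9 of \cite{BC16}, the orbit maps identify $\Cp \hat{\otimes}_{K_n} \Khat^{\Gamma_n\dan}$ with the analytic functions on $\Gamma_n$ that are invariant under the one-parameter group generated by Sen's operator, which is a nonzero element of $\Cp \otimes \Lie(\Gamma)$. Hence $m=\dim \Gamma-1$.
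\item If $K_\infty$ is the unramified $\Zp$-extension of $\Qp$, with Frobenius map $\varphi$, then $\varphi-1$ is onto on the residue field and hence on $\Khat$. An element $x$ such that $\varphi(x)=x+1$ shows that $m=1$, and we can take $\partial_1 = \log \varphi$.
\end{enumerate}
\end{rema}

For the next result, we use the notation of \S 5 of \cite{Be16}. Thus $K_\infty/K$ is a Lubin-Tate extension attached to $F$, the field of coefficients $E$ contains the Galois closure of $F$, and $I$ is a closed interval that does not contain $0$. There is one operator $\partial_\tau$ for each embedding $\tau : F \to E$, and these operators commute.

\begin{prop}\label{percoord}
The ring $(E \otimes_F \bt^I_K)^{\la}$, with the derivations $\{\partial_\tau\}_{\tau \neq \Id}$, has small coordinates.
\end{prop}

\begin{proof}
This is contained in \S 5 of \cite{Be16}. The $\partial_\tau$ are continuous on the $\Gamma_n$-analytic vectors for $n \gg 0$ (see the proof of theorem 5.4 of ibid.), and the periods $\{y_\tau\}_{\tau \neq \Id}$ form a system of coordinates. By lemma 5.3 of ibid., each $y_\tau$ is a limit of elements of $\cup_{\ell} \OO_E[\varphi_q^{-\ell}(u)]$. These elements are locally $F$-analytic, and hence killed by all the $\partial_\tau$ with $\tau \neq \Id$.
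\end{proof}

\section{Twisted Taylor expansions}
\label{taysec}

In this section and the next, $\cL$ has small coordinates, $m \geq 1$, and $\cA$ is a differential subring of $\cL$. Let $S$ be a differential $\cA$-algebra, generated as such by $y_1,\hdots,y_k$. A \emph{point} of $S$ is an $\cA$-algebra map $\psi : S \to \cL$, and a \emph{differential point} is a point that commutes with the $\partial_i$. These are the formal solutions and the solutions of the introduction. Limits of points are taken for the topology of pointwise convergence for $|\cdot|$.

If $R$ is a differential ring, then $e^{X\partial} = \sum_\alpha X^\alpha \partial^\alpha/\alpha!$ is a ring automorphism of $R[\![X_1,\hdots,X_m]\!]$, with inverse $e^{-X\partial}$. Following \cite{LT24}, we attach to a point $\psi$ the map $\Tay_\psi = e^{-X\partial} \circ \psi \circ e^{X\partial}$ from $S$ to $\cL[\![X]\!]$. Explicitly,
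\[ \Tay_\psi(f) = \sum_{\alpha,\beta \in \NN^m} \frac{(-1)^{|\beta|}}{\alpha!\,\beta!} \, \partial^\beta\big(\psi(\partial^\alpha f)\big) \, X^{\alpha+\beta}. \]

\begin{lemm}\label{taylor}
The map $\Tay_\psi$ is an $\cA$-algebra map, the constant term of $\Tay_\psi(f)$ is $\psi(f)$, and $\Tay_\psi(\partial_i f) = (\partial_i + \partial/\partial X_i) \Tay_\psi(f)$.
\end{lemm}

\begin{proof}
The first two assertions are clear, since $\psi$ is the identity on $\cA$. The third one follows from the formulas
\[ e^{X\partial}(\partial_i f) = \frac{\partial}{\partial X_i} e^{X\partial}(f) \quad\text{and}\quad e^{-X\partial} \circ \frac{\partial}{\partial X_i} = \Big(\partial_i + \frac{\partial}{\partial X_i}\Big) \circ e^{-X\partial}. \qedhere \]
\end{proof}

\begin{defi}
A point $\psi$ is \emph{moderate} if there exist an index $n$ and constants $c,\lambda \geq 1$ such that $\psi(\partial^\alpha y_j) \in \cL_n$ and $\|\psi(\partial^\alpha y_j)\|_n \leq c \lambda^{|\alpha|}$ for all $\alpha$ and $j$.
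\end{defi}

\begin{prop}\label{modsol}
If $\psi$ is moderate, there exists $\rho>0$ such that $\Tay_\psi(S) \subset \cL\langle X \rangle_\rho$. If $\xi$ is a system of coordinates with $|\xi| \leq \rho$, then $\psi_\xi : f \mapsto \Tay_\psi(f)(\xi)$ is a differential point of $S$, and $\psi_\xi \to \psi$ as $|\xi| \to 0$.
\end{prop}

\begin{proof}
By increasing $n$ and $\lambda$, we can assume that each $\partial_i$ has norm $\leq \lambda$ on $\cL_n$. Since $|1/\alpha!| \leq p^{|\alpha|}$, the coefficient of $X^\gamma$ in $\Tay_\psi(y_j)$ has norm $\leq c (p\lambda)^{|\gamma|}$ in $\cL_n$. If $\rho < 1/(p\lambda)$, then $\Tay_\psi(y_j) \in \cL\langle X \rangle_\rho$. This ring contains $\cA$ and is stable under $\partial_i + \partial/\partial X_i$, so that it contains $\Tay_\psi(S)$ by lemma \ref{taylor}.

The same lemma and \eqref{chain} show that $\psi_\xi$ is a differential point. If $f \in S$, then $\Tay_\psi(f)$ belongs to some $\cL_{n'}\langle X \rangle_\rho$. If $c(f)$ is its norm there, then $|\psi_\xi(f)-\psi(f)| \leq c(f) \cdot |\xi|/\rho$.
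\end{proof}

\begin{lemm}\label{fintype}
If $y_1,\hdots,y_k$ generate $S$ as an $\cA$-algebra, then every point is moderate.
\end{lemm}

\begin{proof}
Write $\partial_i y_j = Q_{ij}(y)$ with $Q_{ij} \in \cA[Y_1,\hdots,Y_k]$. Take $n \gg 0$ such that $\cL_n$ contains the $\psi(y_j)$ and the coefficients of the $Q_{ij}$, and let $A = \cA \cap \cL_n$. Endow $A[Y]$ with the Gauss norm that extends $\|\cdot\|_n$ and for which $\|Y_j\| = \max(1,\|\psi(y_j)\|_n)$. The derivation of $A[Y]$ that extends $\partial_i$ and sends $Y_j$ to $Q_{ij}$ lifts the derivation $\partial_i$ of $S$, and it is bounded by Leibniz' rule. The lemma follows, since $\|\psi(Q(y))\|_n \leq \|Q\|$ if $Q \in A[Y]$.
\end{proof}

\section{An ultrametric Riquier theorem}
\label{riqsec}

A general system of partial differential equations has infinitely many free initial conditions. Choosing the wrong ones leads to divergent series, as for the heat equation. We now make a choice that works for all systems. Assume that $S$ is a domain that contains $\cA$, and let $\cF = \Frac(\cA)$.

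If $v=(\alpha,j) \in \NN^m \times \{1,\hdots,k\}$, let $y_v = \partial^\alpha y_j$, let $|v|=|\alpha|$ be the order of $v$, and let $v+e_i = (\alpha+e_i,j)$. We order these indices by the lexicographic order on $(|\alpha|,\alpha_1,\hdots,\alpha_m,j)$. Each index has finitely many predecessors, and $w<v$ implies that $w+e_i<v+e_i$.

We say that $v$ is \emph{principal} if $y_v$ is algebraic over $\cF(\{y_w\}_{w<v})$, and \emph{parametric} otherwise. The $y_v$ with $v$ parametric form a transcendence basis of $\Frac(S)$ over $\cF$.

\begin{lemm}\label{normal}
There exist $s \geq 1$ and $h \neq 0$ in $\cA[\{y_v\}_{|v|<s}]$ such that the following holds, with $B = \cA[\{y_v\}_{|v|<s},1/h]$.
\begin{enumerate}
\item If $u$ is principal and $|u| \geq s$, then $u=v+e_i$ for some $i$ and some principal $v$.
\item If $u$ is principal and $|u|=s$, then $y_u \in B + \sum_{|w|=s,\, w<u} B \cdot y_w$.
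\item If $g \in B$, then $\partial_i g \in B + \sum_{|w|=s} B \cdot y_w$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $v$ be principal and let $Q$ be the minimal polynomial of $y_v$ over $\cF(\{y_w\}_{w<v})$. We apply $\partial_i$ to the equation $Q(y_v)=0$. Since $Q'(y_v) \neq 0$, we get
\begin{equation}\label{quasilin}
y_{v+e_i} = b + \sum_{w<v} a_w \cdot y_{w+e_i} \quad\text{with } b, a_w \in \cF(\{y_{w'}\}_{w' \leq v}).
\end{equation}
In particular, $v+e_i$ is principal. By Dickson's lemma, the principal indices are therefore the translates by $\NN^m$ of finitely many of them. If $s$ is greater than their orders, then (1) holds. If $u=v+e_i$ has order $s$, then the coefficients of \eqref{quasilin} are rational functions of the $y_w$ with $|w|<s$. We take for $h$ a common denominator of these finitely many coefficients, which gives (2). Item (3) follows from Leibniz' rule.
\end{proof}

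Let $\Pi$ be the set of parametric indices of order $\geq s$.

\begin{theo}\label{riquier}
The ring $S[1/h]$ is the polynomial ring over $B$ in the variables $\{y_v\}_{v \in \Pi}$. If $\psi : S[1/h] \to \cL$ is an $\cA$-algebra map such that $\{\psi(y_v)\}_{v \in \Pi}$ is a bounded subset of some $\cL_n$, then $\psi$ is a moderate point of $S$.
\end{theo}

\begin{proof}
We first show by induction on $u$ that if $|u| \geq s$, then $y_u$ is a polynomial over $B$ in the $y_w$ with $w \in \Pi$ and $w \leq u$. This is clear if $u \in \Pi$, and follows from (2) of lemma \ref{normal} if $u$ is principal of order $s$. Otherwise, $u=v+e_i$ with $v$ principal of order $\geq s$, and $y_v$ is a polynomial in the $y_w$ with $w \in \Pi$ and $w<v$. By (3) of lemma \ref{normal}, its derivative involves only $B$, these $y_w$, the $y_{w+e_i}$, and derivatives of order $s$. All these indices are $<u$, which finishes the induction. The $\{y_v\}_{v \in \Pi}$ are algebraically independent over $B$, because $B$ is algebraic over the field generated by $\cF$ and the parametric $y_v$ of order $<s$. This proves the first assertion.

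We now repeat this induction with estimates. Let $g_1,\hdots,g_N$ denote the generators $\{y_v\}_{|v|<s}$ and $1/h$ of $B$. Consider the relations given by (2) of lemma \ref{normal}, and those given by (3) for $g=g_1,\hdots,g_N$. They involve finitely many coefficients in $B$. We write each one as a polynomial in $g_1,\hdots,g_N$ over $\cA$, and call these the \emph{structure polynomials}.

Increase $n$ so that the $\partial_i$ are continuous on $\cL_n$, and so that $\cL_n$ contains the $\psi(g_l)$ and the coefficients of the structure polynomials. Let $A=\cA \cap \cL_n$. Let $M \geq 1$ be an upper bound for the $\|\psi(g_l)\|_n$ and for the $\|\psi(y_v)\|_n$ with $v \in \Pi$. Endow $A[G_1,\hdots,G_N]$ with the Gauss norm that extends $\|\cdot\|_n$ and for which $\|G_l\|=M$. Let $D \geq M$ be an upper bound for the norms of the structure polynomials and for the norms of the $\partial_i$ on $\cL_n$.

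If $v=(\alpha,j)$, let $\omega(v) = j + k \sum_{i=1}^m \alpha_i (s+1)^{m-i}$. If $w<u$ both have order $s$, then $\omega(w)+1 \leq \omega(u)$, since the $\alpha_i$ are digits in base $s+1$. For $|v| \geq s$, let
\[ \mu_v = D^{\omega(v)} \Lambda^{|v|-s}, \quad\text{where}\quad \Lambda = D \cdot \max_{|w|=s} D^{\omega(w)}, \]
and let $\lambda_i = D^{k(s+1)^{m-i}} \Lambda$. These numbers have the following properties:
\begin{enumerate}
\item[(a)] $\mu_v \geq D$ and $\mu_{v+e_i} = \lambda_i \mu_v$;
\item[(b)] $D \mu_w \leq \mu_u$ if $w<u$ and $|w|=|u|=s$;
\item[(c)] $D \leq D \mu_w \leq \lambda_i$ if $|w|=s$.
\end{enumerate}
Extend the Gauss norm to $R = A[G_1,\hdots,G_N,\{Y_v\}_{v \in \Pi}]$ by $\|Y_v\|=\mu_v$. Let $\pi : R \to S[1/h]$ send $G_l$ to $g_l$ and $Y_v$ to $y_v$. Since $\mu_v \geq M$, we have $\|\psi \circ \pi(P)\|_n \leq \|P\|$ for all $P \in R$.

We claim that if $|u| \geq s$, there exists $P_u \in R$, involving only variables $Y_w$ with $w \leq u$, such that $\pi(P_u)=y_u$ and $\|P_u\| \leq \mu_u$.

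If $u \in \Pi$, we take $P_u=Y_u$. If $u$ is principal of order $s$, we take $P_u = b + \sum a_w P_w$, where $b$ and the $a_w$ are the structure polynomials of the relation for $y_u$. Its norm is $\leq \mu_u$ by (a) and (b).

Otherwise, $u=v+e_i$ with $v$ principal of order $\geq s$. We obtain $P_u$ by differentiating each monomial of $P_v$ by Leibniz' rule, with the following replacements.
\begin{itemize}
\item A coefficient $c \in A$ is replaced with $\partial_i c$, whose norm is $\leq D \|c\|_n \leq \lambda_i \|c\|_n$.
\item A variable $G_l$ is replaced with $b+\sum_{|w|=s} a_w P_w$, where $b$ and the $a_w$ are the structure polynomials of the relation for $\partial_i g_l$. By (c), the norm of this polynomial is $\leq \lambda_i \leq \lambda_i \|G_l\|$.
\item A variable $Y_w$ is replaced with $P_{w+e_i}$. This polynomial has already been constructed since $w<v$, and its norm is $\leq \lambda_i \|Y_w\|$ by (a).
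\end{itemize}
We have $\pi(P_u) = \partial_i y_v = y_u$, and the ultrametric inequality gives $\|P_u\| \leq \lambda_i \|P_v\| \leq \mu_u$. This proves the claim. Hence $\|\psi(y_u)\|_n \leq \mu_u$ if $|u| \geq s$, and $\psi$ is moderate by (a).
\end{proof}

\section{A nonlinear monodromy theorem}
\label{monsec}

The following result, together with proposition \ref{percoord}, gives theorem C.

\begin{theo}\label{mono}
Let $\cL$ have small coordinates, let $\cA$ be a differential subring of $\cL$, and let $S$ be a differential $\cA$-algebra.
\begin{enumerate}
\item If $S$ is of finite type over $\cA$, then every point of $S$ is a limit of differential points.
\item If $S$ is a domain that contains $\cA$ and is finitely generated as a differential $\cA$-algebra, and if $h$ is as in lemma \ref{normal}, then every point $\psi$ of $S$ with $\psi(h) \in \cL^\times$ is a limit of differential points.
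\end{enumerate}
\end{theo}

\begin{proof}
Item (1) follows from lemma \ref{fintype} and proposition \ref{modsol}. In case (2), $\psi$ extends to $S[1/h] = B[\{y_v\}_{v \in \Pi}]$. A finite subset $\Sigma$ of $S$ involves finitely many of the variables $y_v$. Let $\psi'$ be the point that agrees with $\psi$ on $B$ and on these variables, and that sends the other variables to $0$. It agrees with $\psi$ on $\Sigma$ and it is moderate by theorem \ref{riquier}, so that proposition \ref{modsol} applies to it.
\end{proof}

\begin{rema}
Consider an integrable linear system $\partial_\tau(H)+D_\tau H=0$. Item (1), applied to the polynomial ring in the entries of $H$ and to the point $H \mapsto \Id$, gives a solution close to $\Id$. This is the first step of the proof of theorem 6.1 of \cite{Be16}.
\end{rema}

In order to prove saturation, we need injective differential points. We get them by moving the system of coordinates.

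\begin{theo}\label{universal}
Let $\cL$ be an algebraically closed field, whose norm is an absolute value, and which has small coordinates. If $\cF$ is a differential subfield of $\cL$ of cardinality $<\cont$, then every finitely generated differential field extension $\cE$ of $\cF$ embeds in $\cL$ over $\cF$. In particular, $\cL$ is differentially closed.
\end{theo}

\begin{proof}
Write $\cE=\Frac(S)$, where $S$ is generated by $y_1,\hdots,y_k$ as a differential $\cF$-algebra. Since $\Zp$ has cardinality $\cont$, we can choose elements $c_v \in \Zp$, for $v$ parametric, that are algebraically independent over $\cF$. As $\cL$ is algebraically closed, the map $y_v \mapsto c_v$ extends to an embedding of fields $\psi : \cE \to \cL$ over $\cF$. By theorem \ref{riquier}, $\psi$ is a moderate point of $S$. Let $\rho \in p^{\ZZ}$ be as in proposition \ref{modsol}, and let $\xi$ be a system of coordinates with $|\xi| \leq \rho$.

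If $f \in S$ is nonzero, then the series $\Tay_\psi(f)$ is nonzero, because its constant term is $\psi(f)$. There are fewer than $\cont$ such series. We claim that there exists $a \in \Qp^m$, with $|a| \leq \rho$, such that none of them vanishes at $\xi+a$.

View each of them as a series in $X_2,\hdots,X_m$ whose coefficients are series in $X_1$ over the completion of $\cL$, and select one nonzero coefficient. By Strassmann's theorem, this coefficient has finitely many zeroes in the closed disk of radius $\rho$. There are $\cont$ possible values of $a_1$, so we can choose one for which all our series remain nonzero after setting $X_1=\xi_1+a_1$. The claim follows by induction on $m$.

The tuple $\xi+a$ is again a system of coordinates. Hence $\psi_{\xi+a}$ is an injective differential point of $S$, and it extends to an embedding of $\cE$.

Finally, suppose that a finite system of equations and inequations over $\cL$ has a solution $y$ in some extension. Let $\cF$ be the differential field generated by the coefficients of the system, and let $\cE$ be generated over $\cF$ by $y$. The image of $y$ under an embedding of $\cE$ in $\cL$ over $\cF$ is a solution in $\cL$.
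\end{proof}

The theory of differentially closed fields of characteristic $0$ with $m$ commuting derivations is complete and eliminates quantifiers \cite{McG00}. The embedding property of theorem \ref{universal} therefore says exactly that $\cL$ is $\cont$-saturated. Recall also that a complete theory has, up to isomorphism, at most one saturated model of cardinality $\cont$, and that every model of cardinality $\leq \cont$ embeds in it.

\begin{theo}\label{lieclosed}
If $K$ is a complete valued extension of $\Qp$ and $K_\infty/K$ is a $p$-adic Lie extension, then the algebraic closure $\cU = \Kbar \cdot \Khat^{\la}$ of $\Khat^{\la}$ is differentially closed and $\cont$-saturated. If $K$ has cardinality $\cont$, then the isomorphism class of $\cU$ depends only on $m$.
\end{theo}

\begin{proof}
This follows from proposition \ref{liecoord} and theorem \ref{universal} (the former suffices if $m=0$). If $K$ has cardinality $\cont$, then so do the completion of $\Kbar$ and its subfield $\cU$.
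\end{proof}

\begin{rema}
Theorem \ref{lieclosed} can be stated without choosing coordinates. Let $\cE$ be an extension field of $\cU$ to which the action of $\Lie(\Gamma)$ by derivations extends. If the kernel of $\Khat^{\la} \otimes_{\Qp} \Lie(\Gamma) \to \cD$ acts by zero on $\cE$, then $\cD$ acts on $\cE$. Every finite system of polynomial equations in the unknowns and their iterated derivatives along $\Lie(\Gamma)$, with coefficients in $\cU$ and a solution in $\cE$, then has a solution in $\cU$. In the situation of (1) of remark \ref{valuem}, this kernel is the line given by Sen's operator. The vanishing of Sen's operator is thus the only constraint on the differential algebra of $\cU$.
\end{rema}

\section{Logarithms of automorphisms of $\Cp$}
\label{autsec}

In this section, derivations are not assumed to commute. Let $\sigma=(\sigma_1,\hdots,\sigma_r)$ be a basis of a closed free pro-$p$ subgroup of $G_{\Qp}$. Since $G_{\Qp}$ is torsion free, the case $r=1$ is that of an element $\sigma \neq 1$ with $\sigma^{p^n} \to 1$. For $n \geq 0$, let $\Delta_{i,n} = (\sigma_i^{p^n}-1)/p^2$. If $z \in \Cp$, let
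\[ \|z\|_n = \sup_{\ell \geq 0} \ \sup_{i_1,\hdots,i_\ell} |\Delta_{i_1,n} \cdots \Delta_{i_\ell,n}(z)|. \]
Let $\cL_n$ be the set of $z$ with $\|z\|_n<+\infty$, and let $\cL = \Cp^{\sigma\dla} = \cup_{n \geq 0} \cL_n$.

\begin{prop}\label{sigmala}
The $\cL_n$ form an exhaustion of $\cL$, and $\cL$ is an algebraically closed field that contains $\Qpbar$. The formula $\partial_i(z) = \lim_{n} (\sigma_i^{p^n}(z)-z)/p^n$ defines a continuous derivation $\partial_i = \log \sigma_i$ of $\cL$, and $\sigma_i^{p^N} = \exp(p^N \partial_i)$ on $\cL_n$ if $N \geq n$. If $r=1$, then $\cL$ is the set of $z \in \Cp$ such that $t \mapsto \sigma^t(z)$ is locally analytic on $\Zp$.
\end{prop}

\begin{proof}
The space $\cL_n$ is complete, and $\Delta_{i,n}$ acts on it with norm $\leq 1$. If $\Delta=\Delta_{i,n}$, then $\Delta(yz) = \Delta(y) z + y \Delta(z) + p^2 \Delta(y)\Delta(z)$, so that $\|\cdot\|_n$ is submultiplicative. We have
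\[ \Delta_{i,n+1} = \frac{(1+p^2\Delta)^p-1}{p^2} \in p\Delta \cdot \ZZ[\Delta]. \]
Hence $|z| \leq \|z\|_{n+j} \leq \max(|z|,p^{-j}\|z\|_n)$, and the $\cL_n$ form an exhaustion. An element of $\Qpbar$ is fixed by all the $\sigma_i^{p^n}$ for $n \gg 0$, so that $\Qpbar \subset \cL$. By lemma \ref{algclosed}, $\cL$ is an algebraically closed field.

The map $\sigma_i^{p^n}=1+p^2\Delta$ is an automorphism of the Banach algebra $\cL_n$ at distance $\leq p^{-2}$ from the identity. Its logarithm is therefore a derivation of $\cL_n$ of norm $\leq p^{-2}$, of which it is the exponential. This derivation is $p^n \partial_i$.

Assume that $r=1$. If $z \in \cL_n$, then $\sigma^{p^n t}(z) = \sum_{\ell} \binom{t}{\ell} p^{2\ell} \Delta^\ell(z)$ is analytic in $t \in \Zp$, since $p^{2\ell}/\ell! \to 0$. Conversely, the map $f(t) \mapsto f(t+p^2)-f(t)$ has norm $\leq p^{-2}$ on the Tate algebra in $t$. If $t \mapsto \sigma^{p^n t}(z)$ is analytic on $\Zp$, we therefore have $z \in \cL_{n+2}$.
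\end{proof}

The next result is a form of almost \'etale descent. It uses proposition 9 of \cite{Ta67}: if $M_\infty$ is a ramified $\Zp$-extension of a finite extension of $\Qp$ and $L/M_\infty$ is finite, then the image of $\OO_L$ by the trace contains the maximal ideal of $\OO_{M_\infty}$. Note that $L$ is again such a $\Zp$-extension.

\begin{lemm}\label{descent}
For all $N \gg 0$ and all $b \in \Cp^r$, there exists $y \in \Cp$ such that $|y| \leq p|b|$ and $\sigma_i^{p^N}(y)-y=b_i$ for all $i$.
\end{lemm}

\begin{proof}
Let $s_i=\sigma_i^{p^N}$ and let $H$ be the closed subgroup generated by the $s_i$. It is free, as a closed subgroup of a free pro-$p$ group. It surjects onto $(p^N \Zp)^r$, so that its rank is $r$ and the $s_i$ form a basis of $H$.

Let $M/\Qp$ be a finite Galois extension of degree $\geq r+1$. For $N \gg 0$, we have $H \subset G_M$. By local class field theory, the space of continuous homomorphisms $G_M \to \Qp$ has dimension $\geq r+2$. Those that vanish on $H$ form a space of dimension $\geq 2$, so that one of them is ramified. Hence $\Qpbar^H$ contains a ramified $\Zp$-extension $M_\infty$ of $M$. If $H'$ is an open normal subgroup of $H$, then $\Qpbar^{H'}/\Qpbar^H$ comes by extension of scalars from a Galois extension with group $H/H'$ between two finite extensions of $M_\infty$. Tate's result gives $\theta \in \Qpbar^{H'}$ with $|\theta| \leq p$ and $\sum_{g \in H/H'} g(\theta)=1$.

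By density and successive approximations, it is enough to treat the case of a nonzero $b \in \Qpbar^r$, and to find $y$ with $|y| \leq p|b|$ and $|s_i(y)-y-b_i| \leq |b|/p$. Let $\Lambda$ be the closed ball of radius $|b|$ in a finite Galois extension of $\Qp$ that contains the $b_i$. The group $\Lambda \rtimes H$ is pro-$p$ and $H$ is free, so there is a continuous cocycle $c : H \to \Lambda$ with $c(s_i)=b_i$. Choose $H'$ such that $|c(g)| \leq |b|/p^2$ for $g \in H'$. Take $\theta$ as above and a set $R$ of representatives of $H/H'$, and let $y = -\sum_{g \in R} c(g) g(\theta)$. We have $|y| \leq p|b|$ and
\[ s_i(y) = c(s_i) - \sum_{g \in R} c(s_i g) \cdot s_i g(\theta). \]
The set $s_i R$ is another set of representatives, and $c$ is constant on cosets of $H'$ up to $|b|/p^2$. Hence $|s_i(y)-y-b_i| \leq |b|/p$.
\end{proof}

We can now prove theorem A.

\begin{theo}\label{onesigma}
If $r=1$, then $\Cp^{\sigma\dla}$ has small coordinates for the derivation $\log \sigma$. It is a saturated differentially closed field of cardinality $\cont$.
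\end{theo}

\begin{proof}
By lemma \ref{descent}, there exist $N$ and $x \in \Cp$ such that $\sigma^{p^N}(x)=x+p^N$. We have $x \in \cL_N$ and $(\log \sigma)(x)=1$. The elements $x-a$ with $a \in \Qpbar$ are coordinates, and they can be made arbitrarily small. The theorem follows from proposition \ref{sigmala} and theorem \ref{universal}.
\end{proof}

If $r \geq 2$, we can no longer use Taylor expansions. We integrate the equations instead, and look for a fixed point of the resulting semilinear action.

\begin{prop}\label{fixed}
Let $X=(X_1,\hdots,X_e)$, and take $f_{ij} \in \cL\langle X \rangle_1$ for $1 \leq i \leq r$ and $1 \leq j \leq e$. There exists $y \in \cL^e$, with $|y| \leq 1$, such that $\partial_i(y_j)=f_{ij}(y)$ for all $i$ and $j$.
\end{prop}

\begin{proof}
Choose $n$ such that the $f_{ij}$ belong to $R=\cL_n\langle X \rangle_1$. The map $D_i = \partial_i + \sum_j f_{ij} \cdot \partial/\partial X_j$ is a continuous derivation of $R$. Take $N \geq n$ such that lemma \ref{descent} applies and each $p^N D_i$ has norm $\leq p^{-2}$, and let $s_i=\sigma_i^{p^N}$. The map $\tilde{s}_i = \exp(p^N D_i)$ is an automorphism of $R$, at distance $\leq p^{-2}$ from the identity, whose restriction to $\cL_n$ is $s_i$. Write $\tilde{s}_i(X_j) = X_j + F_{ij}$, so that $\|F_{ij}\| \leq p^{-2}$.

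We first find $y \in \OO_{\Cp}^e$ such that $s_i(y_j)-y_j = F_{ij}(y)$ for all $i,j$. Suppose that $y$ satisfies these equations up to errors $\varepsilon_{ij} = F_{ij}(y)-s_i(y_j)+y_j$, with $|\varepsilon_{ij}| \leq \eta \leq p^{-2}$. This holds for $y=0$. By lemma \ref{descent}, there exists $u \in \Cp^e$ with $|u| \leq p\eta$ and $s_i(u_j)-u_j=\varepsilon_{ij}$. The errors for $y+u$ are the $F_{ij}(y+u)-F_{ij}(y)$, whose norms are $\leq p^{-2}|u| \leq \eta/p$. This process converges to a solution $y$.

Let $\mathrm{ev} : R \to \Cp$ be the evaluation at $y$, which has norm $\leq 1$. The continuous ring maps $s_i \circ \mathrm{ev}$ and $\mathrm{ev} \circ \tilde{s}_i$ agree on $\cL_n$ and on the $X_j$, so that they are equal. Since $(\tilde{s}_i-1)/p^2$ has norm $\leq 1$, this implies that $\|\mathrm{ev}(f)\|_N \leq \|f\|$ for $f \in R$. Hence $\mathrm{ev}$ is a continuous map from $R$ to $\cL_N$. By taking logarithms, we get $\partial_i \circ \mathrm{ev} = \mathrm{ev} \circ D_i$. Applied to $X_j$, this says that $y_j \in \cL_N$ and that $\partial_i(y_j)=f_{ij}(y)$.
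\end{proof}

\begin{theo}\label{free}
Let $\cE$ be an extension field of $\cL=\Cp^{\sigma\dla}$, endowed with $r$ derivations that extend $\partial_1,\hdots,\partial_r$. Every finite system of differential polynomial equations and inequations over $\cL$ that has a solution in $\cE$ has a solution in $\cL$.
\end{theo}

\begin{proof}
By adding unknowns for inverses and for iterated derivatives, we can assume that the system consists of polynomial equations in $(y,\partial_1 y,\hdots,\partial_r y)$, where $y$ is a tuple. Let $y$ be a solution in $\cE$, and let $\cE'=\cL(y,\partial_1 y,\hdots,\partial_r y)$. Since we are in characteristic $0$, each derivation $\partial_i : \cL(y) \to \cE'$ extends to a derivation $\cE' \to \cE'$. We can therefore replace $\cE$ with $\cE'$, and assume that $\cE$ is finitely generated as a field over $\cL$.

Write $\cE=\cL(t,z)$, where $t=(t_1,\hdots,t_e)$ is a transcendence basis and where the minimal polynomial $P(t,Z)$ of $z$ over $\cL(t)$ belongs to $\cL[t][Z]$. Let $P'=\partial P/\partial Z$. There exists $h \neq 0$ in $\cL[t]$ such that the ring
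\[ B=\cL[t,1/h,z] \simeq \cL[t,1/h][Z]/(P) \]
contains $y$, the $\partial_i t_j$, the $\partial_i z$, and $1/P'(t,z)$. This ring is stable under the $\partial_i$. It is enough to construct an $\cL$-algebra map $B \to \cL$ that commutes with them.

Choose $c \in \ZZ^e$ with $h(c) \neq 0$, and a root $z_0 \in \cL$ of $P(c,Z)$. This root is simple, because $P'(t,z)$ is a unit of $B$. Take $n$ such that $\cL_n$ contains $z_0$, $1/h(c)$, $1/P'(c,z_0)$, and the coefficients of $h$ and $P$. If $\ell \gg 0$, then $h(c+p^\ell X)$ is a unit of $\cL_n\langle X \rangle_1$, and $P(c+p^\ell X,Z)$ has a root in this ring by Newton's method. We obtain an $\cL$-algebra map $\iota : B \to \cL\langle X \rangle_1$ with $\iota(t)=c+p^\ell X$.

By proposition \ref{fixed}, there exists $x \in \cL^e$ with $|x| \leq 1$ such that $\partial_i(x_j) = p^{-\ell} \iota(\partial_i t_j)(x)$. Let $\psi : B \to \cL$ be the map $f \mapsto \iota(f)(x)$. The maps $\partial_i \circ \psi$ and $\psi \circ \partial_i$ are derivations along $\psi$ that agree on $\cL$ and on the $t_j$. They therefore agree on $1/h$. They also agree on $z$, because $P(t,z)=0$ and $P'(t,z)$ is a unit. Hence they are equal.
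\end{proof}

\section{Valued differential fields}
\label{valsec}

We finish with the proof of theorem E. We use the following results on nontrivially valued henselian fields of characteristic $0$.

By \cite{Ba91} and \cite{Fl11}, these fields eliminate field quantifiers relative to their leading term structures. This has two consequences. The first one is that a dense henselian subfield is an elementary substructure, since it has the same leading term structures. The second one is that a definable subset of affine space is a finite union of sets $O \cap Y$, with $O$ open and definable and $Y$ Zariski closed. Indeed, the leading terms of a polynomial are locally constant where it does not vanish. In addition, these fields are algebraically bounded \cite{vdD89}.

Let $T$ be the complete theory of such a valued field. We add a predicate for each formula, so that $T$ is model complete. Let $T^m$ be the theory of the models of $T$ endowed with $m$ commuting derivations that vanish on the elements definable without parameters. Fornasiero and Terzo prove in \cite{FT23} that $T^m$ has a model completion $T^m_g$. As $T^m$ is inductive, the models of $T^m_g$ are the existentially closed models of $T^m$. In \S 3 of ibid., they also prove that $T^1_g$ is complete, that it eliminates quantifiers in any language in which $T$ does, and that it is obtained from $T^1$ by adding the following axiom scheme. If $W$ is a subset of affine $2k$-space, definable with parameters in the valued field, whose projection to the first $k$ coordinates has nonempty interior, then $W$ contains a point of the form $(y,\partial y)$.

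\begin{theo}\label{ake}
Let $\cL$ be a valued field with small coordinates for $m \geq 1$ derivations, and let $\cC$ be a dense henselian subfield of $\cL$ on which they vanish. If $T$ is the theory of $\cC$, then $\cL$ is a model of $T^m_g$, and its theory depends only on $T$ and $m$. If $m=1$ and $T$ is decidable, then the theory of $\cL$ is decidable.
\end{theo}

\begin{proof}
By lemma \ref{algclosed}, $\cL$ is henselian. Hence $\cC$ is an elementary substructure of the valued field $\cL$, and $\cL$ is a model of $T^m$. We show that it is existentially closed.

Let $\cE \supset \cL$ be a model of $T^m$, so that $\cE$ is an elementary extension of the valued field $\cL$. Let $y$ be a tuple of elements of $\cE$ and let $J(y)$ be a finite tuple of derivatives of $y$. Let $\Phi$ be a formula of the language of valued fields, with parameters in $\cL$, that is satisfied by $J(y)$. We need to find a tuple $y'$ in $\cL$ such that $J(y')$ satisfies $\Phi$.

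Let $S$ be the differential $\cL$-algebra generated by $y$. By theorem \ref{riquier}, $S[1/h]$ is a polynomial ring over $\cL[b,1/h]$, for some finite tuple $b$ of elements of $S$ that contains $J(y)$ and $h$. The conditions ``$J(y)$ satisfies $\Phi$'' and ``$h \neq 0$'' define over $\cL$ a subset of affine space that contains $b$. One of its pieces $O \cap Y$ contains $b$. Hence $Y$ contains the smallest $\cL$-subvariety $V$ that contains $b$.

The set $O \cap V$ has a point in $\cE$, and therefore a point $b'$ in $\cL$. There is a point $\psi$ of $S$ with $\psi(b)=b'$, and $\psi(h) \neq 0$. By (2) of theorem \ref{mono}, there is a differential point $\psi'$ with $\psi'(b) \in O$. We also have $\psi'(b) \in V \subset Y$, so that we can take $y'=\psi'(y)$. This proves that $\cL$ is a model of $T^m_g$.

Let $(\cL',\cC')$ be another pair with the same $T$ and $m$. The fields $\cC$ and $\cC'$ have a common elementary extension, which we endow with the zero derivations and embed in a model $\mathcal{M}$ of $T^m_g$. By the definition of a model completion, $\cL$ and $\mathcal{M}$ are elementarily equivalent over $\cC$, and $\cL'$ and $\mathcal{M}$ are elementarily equivalent over $\cC'$. Finally, if $m=1$ and $T$ is decidable, then $T^1_g$ is complete and recursively axiomatized.
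\end{proof}

Theorem E follows by applying theorem \ref{ake} to $(\Khat^{\la},K_\infty)$ and to $(\Cp^{\sigma\dla},\Qpbar)$. In the second case, $T$ is the theory of algebraically closed valued fields of characteristic $(0,p)$, which is decidable and eliminates quantifiers in the language of rings with the relation $|x| \leq |y|$ \cite{Ro56}.

The fields $\Cp^{\sigma\dla}$ are thus all isomorphic as differential fields, and all elementarily equivalent as valued differential fields. They nevertheless remember $\sigma$.

\begin{prop}
If $\sigma$ and $\tau$ are as in theorem A, then $\Cp^{\sigma\dla}$ and $\Cp^{\tau\dla}$ are isomorphic as valued differential fields if and only if $\sigma^{p^n}$ and $\tau^{p^n}$ are conjugate in $G_{\Qp}$ for some $n$.
\end{prop}

\begin{proof}
The condition is clearly sufficient. An isomorphism extends by continuity to an automorphism of $\Cp$, which is an element of $G_{\Qp}$. After conjugating $\sigma$, we can therefore assume that the two fields are equal and that $\log \sigma=\log \tau$. Each element of the Banach space $\Cp^{\sigma=1}$ is killed by $\log \tau$, and hence fixed by some $\tau^{p^n}$. By Baire's theorem, one value of $n$ works for all of them. By Galois theory, $\tau^{p^n}=\sigma^a$ with $a \in \Zp$. This gives $p^n \log \tau = a \log \sigma$, and $a=p^n$ since $\log \sigma \neq 0$.
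\end{proof}

\end{document}
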